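\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\GL}{GL}
\newcommand{\id}{\mathrm{id}}

\title{A sharp Pl\"unnecke inequality for noncommutative groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finite symmetric subset of a group. We show that a bound $|A^m|\leq K|A^n|$ controls the sizes of all higher powers of $A$ precisely when $m>\lceil 3n/2\rceil$, and that the control is then polynomial in $K$. The resulting inequalities characterize, up to polynomial equivalence, the possible finite sequences of ratios $|A^h|/|A^{h-1}|$. We also deduce that small doubling implies small tripling, with polynomial bounds, for all balls of radius at least $2$, and we weaken the hypothesis of the one-scale form of Gromov's theorem.
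\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main problem}

Let $A$ be a finite subset of a group, and write
$$A^h:=\{a_1\cdots a_h: a_1,\ldots,a_h\in A\},\qquad A^0:=\{1\}.$$
Which sequences
$$|A|,|A^2|,|A^3|,\ldots$$
can occur? In abelian groups, where $A^h$ is an iterated sumset, questions of Nathanson~\cite{nathanson} have revealed great flexibility at fine scales. Kravitz~\cite{kravitz} showed that finitely many of the differences $|A^h|-|B^h|$ can be given arbitrary signs, and Fox, Kravitz, and Zhang~\cite{FKZ} showed that they can be given arbitrary values. At coarse scales the sequence is constrained by Pl\"unnecke's inequality (see~\cite{petridis}), according to which
$$|A^{n+1}|\leq K|A^n| \quad\text{implies}\quad |A^h|\leq K^h|A^n| \text{ for all } h.$$
Informally, a plateau of length $1$ in the sequence is permanent.

This paper determines what replaces Pl\"unnecke's inequality in an arbitrary group. We call $A$ \emph{symmetric} if it is finite and $1\in A=A^{-1}$, so that the sets $A^h$ are the balls of a Cayley graph.

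It is well known that short plateaus need not be permanent. If $L$ is a finite group, then the subset $A=L\cup\{x,x^{-1}\}$ of the free product $L*\langle x\rangle$ has $|A^2|\leq 5|A|$ and $|A^3|\geq |L|^2$. On the other hand, Ruzsa's triangle inequality shows that a bound on $|A^3|/|A|$, or more generally on $|A^{2n+1}|/|A^n|$, controls all higher powers (see~\cite{BT,tao}). Even shortening this plateau by one step is not straightforward. The strongest result that we know of is due to Tessera and Tointon.

\begin{theorem}[\cite{TT}]\label{thm:TT}
If $A$ is symmetric and $|A^{2n}|\leq K|A^n|$ for some $n\geq 2K^2$, then $|A^{3n}|\leq \exp(\exp(O(K^2)))|A^n|$.
\end{theorem}

\subsection{A sharp threshold}

Our first main result shows that a plateau beginning at $n$ is permanent as soon as it extends past $\lceil 3n/2\rceil$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n,r\geq 1$ be integers, and let $m:=\lceil 3n/2\rceil+r$. If $A$ is a symmetric subset of a group and $|A^m|\leq K|A^n|$, then
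$$|A^h|\leq K^{Ch/r}|A^n|$$
for all $h\geq m$.
\end{theorem}

The case $n=r=1$ is the familiar statement about small tripling. Taking $m=2n$ replaces the doubly exponential bound in Theorem~\ref{thm:TT} by a polynomial one, and it shows that $n=1$ is the only exceptional radius.

\begin{corollary}\label{cor:tripling}
If $A$ is symmetric and $|A^{2n}|\leq K|A^n|$ for some $n\geq 2$, then $|A^{hn}|\leq K^{3Ch}|A^n|$ for all $h\geq 2$.
\end{corollary}

The threshold in Theorem~\ref{thm:main} is exact for every $n$, and the exponent has the correct order of magnitude.

\begin{theorem}\label{thm:sharp}
Let $m\geq n\geq 1$, and let $r:=m-\lceil 3n/2\rceil$.
\begin{enumerate}
\item If $r\leq 0$, then for some $K\ll n^2/(|r|+1)^2$ there are symmetric sets $A$ with $|A^m|\leq K|A^n|$ and with $|A^{m+2}|/|A^n|$ arbitrarily large.
\item If $r\geq 1$ and $h\geq\max\{m,3n\}$, then for arbitrarily large $K$ there are symmetric sets $A$ with $|A^m|\leq K|A^n|$ and $|A^h|\geq K^{h/(7r)}|A^n|$.
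\end{enumerate}
\end{theorem}

Symmetry is essential. Without it, the threshold that comes from the triangle inequality cannot be improved.

\begin{proposition}\label{prop:nonsymmetric}
Let $n\geq 1$. Every finite nonempty set $A$ with $|A^{2n+1}|\leq K|A^n|$ satisfies $|A^{h+1}|\leq K^2|A^h|$ for all $h\geq n$. However, there are finite sets $A\ni 1$ with $|A^{2n}|\ll n^2|A^n|$ and with $|A^{2n+1}|/|A^n|$ arbitrarily large.
\end{proposition}

\subsection{All growth patterns}

One might expect further inequalities in which several short plateaus combine to act like a long one. Our second main result says that for symmetric sets there are none. Write
$$\rho_h(A):=|A^h|/|A^{h-1}|,$$
and for $n\geq 0$ define the interval of integers
$$I_n:=\bigl[n+1,\lceil 3n/2\rceil+1\bigr].$$
Call a sequence of real numbers $\lambda_1,\ldots,\lambda_H\geq 1$ \emph{admissible} if
$$\lambda_h\leq\max_{i\in I_n}\lambda_i\quad\text{whenever $n\geq 0$ and $\max I_n<h\leq H$.}$$

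\begin{theorem}\label{thm:patterns}
Let $H\in\mathbb{N}$. For every symmetric subset $A$ of a group, there is an admissible sequence $\lambda_1,\ldots,\lambda_H$ such that
\begin{equation}\label{eq:pattern}
\log(2\rho_h(A))\asymp_H\lambda_h\quad\text{for all $1\leq h\leq H$.}
\end{equation}
Conversely, for every admissible sequence there is a symmetric subset $A$ of a finite group that satisfies \eqref{eq:pattern}.
\end{theorem}

In an abelian group, Pl\"unnecke's inequality forces $\log(2\rho_h(A))$ to be non-increasing up to constant factors. In general groups, by contrast, the ratios can be huge for $h=1,3,6,10,16,25,39,\ldots$ and bounded for all other $h\leq H$. In particular, we obtain a complete list of the implications among bounds on the ratios.

\begin{corollary}\label{cor:implications}
Let $I\subseteq\mathbb{N}$ be finite and nonempty, and let $h\in\mathbb{N}\setminus I$. For symmetric sets $A$, the ratio $\rho_h(A)$ is bounded by a function of $\max_{i\in I}\rho_i(A)$ if and only if $I_n\subseteq I$ for some $0\leq n<h$. In this case the function can be taken to be a polynomial.
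\end{corollary}

\subsection{Questions about large radii}

In geometric group theory one usually fixes $K$ and takes $n$ large. The ratio $3/2$ remains critical in this regime. For $\theta<3/2$, Theorem~\ref{thm:sharp} gives impermanent plateaus from $n$ to $\lfloor\theta n\rfloor$ with $K$ depending only on $\theta$. At the endpoint we have the following.

\begin{theorem}\label{thm:endpoint}
There is an absolute constant $C$ with the following property. If $A$ is symmetric and $|A^{\lceil 3n/2\rceil}|\leq K|A^n|$ for some $n\geq(2K)^C$, then $|A^h|\leq\exp((2K)^Ch/n)|A^n|$ for all $h\geq n$.
\end{theorem}

Breuillard, Green, and Tao~\cite[Corollary 11.2]{BGT} proved a one-scale form of Gromov's polynomial growth theorem: If $A$ is symmetric and $|A^{2n}|\leq K|A^n|$ for a single $n$ that is large in terms of $K$, then $\langle A\rangle$ is virtually nilpotent. The factor $2$ can be reduced, but not all the way to $1$.

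\begin{theorem}\label{thm:gromov}
If $A$ is symmetric and $|A^{\lceil 3n/2\rceil}|\leq K|A^n|$ for a single $n$ that is large in terms of $K$, then $\langle A\rangle$ is virtually nilpotent. On the other hand, for each $1<\theta<5/4$ there is a $K$ such that, for arbitrarily large $n$, some symmetric set $A$ with $|A^{\lceil\theta n\rceil}|\leq K|A^n|$ generates a group of exponential growth.
\end{theorem}

Logarithms are to base $2$, and implied constants are absolute unless a subscript indicates otherwise.

\section{Main inequalities}

This section contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:endpoint}. We first show that a plateau of length $k\geq n/2$ lets us cover $A^k$ by few translates of an approximate group $P$ of size roughly $|A^n|$. If $k>\lceil n/2\rceil$, then the smaller ball $A^{\lceil n/2\rceil}$ is also covered by few translates of $P\cap g^{-1}Pg$, roughly speaking, for each $g\in A$. The square of this ball contains $A^n$, so the intersection must be nearly as large as $P$. Thus $A$ almost normalizes $P$, and this substitutes for commutativity.

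\subsection{Finding an approximate group}

An \emph{$M$-approximate group} is a symmetric set $P$ such that $P^2\subseteq ZP$ for some set $Z$ of size at most $M$. Note that then $P^i\subseteq Z^{i-1}P$ for all $i\geq 1$. We use Tao's noncommutative Balog--Szemer\'edi--Gowers theorem in the following form.

\begin{theorem}[{\cite[Section 5]{tao}}]\label{thm:BSG}
Let $K\geq 2$, and let $T,B$ be finite nonempty subsets of a group. Suppose that $tb=t'b'$ has at least $(|T||B|)^{3/2}/K$ solutions with $t,t'\in T$ and $b,b'\in B$. Then there are a $K^{O(1)}$-approximate group $P$ and a group element $y$ such that $|P|\leq K^{O(1)}|B|$ and $|B\cap Py|\geq K^{-O(1)}|B|$.
\end{theorem}

\begin{lemma}\label{lem:cover}
Let $A$ be symmetric, and suppose that $1\leq n\leq 2k$ and $|A^{n+k}|\leq K|A^n|$. Then there are an integer $M\leq(2K)^{O(1)}$, an $M$-approximate group $P$, and a set $X$ such that
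$$|P|\leq M|A^n|,\qquad |X|\leq M,\qquad A^k\subseteq PX.$$
\end{lemma}

\begin{proof}
Put $B:=A^n$ and $T:=A^{n+k}$. Each $b\in B$ factors as $b=ss'$ with $s,s'\in A^k$. Then $Bs^{-1}$ and $(Bs^{-1})b=Bs'$ both lie in $T$. Hence at least $|B|^2$ pairs $(t,b)\in T\times B$ satisfy $tb\in T$. By the Cauchy--Schwarz inequality, the number of solutions of $tb=t'b'$ is at least
$$|B|^4/|T|\geq K^{-5/2}(|T||B|)^{3/2}.$$
Let $P_0$ and $y$ be given by Theorem~\ref{thm:BSG}, and put $B':=B\cap P_0y$.

We now apply Ruzsa's covering argument. Choose a maximal set $X\subseteq A^k$ such that the sets $B'x$, for $x\in X$, are pairwise disjoint. These sets lie in $T$, so $|X|\leq|T|/|B'|\leq(2K)^{O(1)}$. Maximality gives
$$A^k\subseteq (B')^{-1}B'X\subseteq (y^{-1}P_0^2y)X.$$
The set $P:=y^{-1}P_0^2y$ is a $(2K)^{O(1)}$-approximate group of size at most $(2K)^{O(1)}|B|$.
\end{proof}

\subsection{Beyond the threshold}

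\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $c:=\lceil n/2\rceil$ and $k:=c+r=m-n$, and take $M,P,X$ from Lemma~\ref{lem:cover}. Fix $g\in A^r$, and write
$$P_g:=g^{-1}Pg,\qquad L:=P^2\cap P_g^2.$$
We have both $A^c\subseteq PX$ and $A^c\subseteq g^{-1}A^k\subseteq P_g\,g^{-1}X$. So $A^c$ is covered by at most $M^2$ sets of the form $Px\cap P_gx'$. Any two elements $y,z$ of such a set satisfy $zy^{-1}\in L$. It follows that $A^c\subseteq LY$ for some $Y$ with $|Y|\leq M^2$. Since $A$ and $L$ are symmetric, we get
$$A^n\subseteq (A^c)^{-1}A^c\subseteq Y^{-1}L^2Y,$$
and therefore
$$|L^2|\geq M^{-4}|A^n|\geq M^{-5}|P|.$$

Choose a maximal set $Z_g\subseteq P_g$ such that the sets $zL^2$, for $z\in Z_g$, are pairwise disjoint. These sets lie in $P_g^5$, which has size at most $M^4|P|$. Thus $|Z_g|\leq M^9$, and maximality gives $P_g\subseteq Z_gL^4\subseteq Z_gP^8$. Equivalently,
\begin{equation}\label{eq:commute}
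Pg\subseteq gZ_gP^8.
\end{equation}

Next, $A^r\subseteq(A^k)^{-1}\subseteq X^{-1}P$. Selecting an element of $A^r$ from each translate $x^{-1}P$ that meets $A^r$, we obtain $E\subseteq A^r$ with $|E|\leq M$ and $A^r\subseteq EP^2$. By \eqref{eq:commute},
$$PA^r\subseteq\bigcup_{g\in E}gZ_gP^{10}\subseteq WP$$
for some set $W$ with $|W|\leq M^{19}$. Induction gives $PA^{ir}\subseteq W^iP$ for all $i\geq 1$. For $h\geq m$ we conclude that
$$|A^h|\leq M^{19\lceil h/r\rceil+1}|A^n|\leq(2K)^{Ch/r}|A^n|.$$
To remove the factor $2$, apply this bound to the $N$-fold Cartesian power of $A$, with $K^N$ in place of $K$. Then take $N$-th roots and let $N\to\infty$.
\end{proof}

\subsection{At the threshold}

When $r=0$ there is no room to conjugate. We instead pigeonhole over radii, in the spirit of~\cite{BGT,TT}.

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
Apply Lemma~\ref{lem:cover} with $k:=\lceil n/2\rceil$. If $C$ is large enough, then $s:=\lfloor k/(M+1)\rfloor$ is positive, and hence $s\gg n/M$. From each set $Px$ (with $x\in X$) that meets $A^k$, choose an element $y_x$ of least word length with respect to $A$. One of the $M+1$ intervals $[is+1,(i+1)s]$, for $0\leq i\leq M$, contains none of these word lengths. Fix such an $i$.

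Each element of $A^{(i+1)s}$ lies in some $Px$. For this $x$ we have $y_x\in A^{is}$ and $Px\subseteq P^2y_x$. Thus $A^{(i+1)s}\subseteq P^2A^{is}$, and by induction
$$A^{(i+u)s}\subseteq P^{2u}A^{is}\subseteq P^{2u+1}X$$
for all $u\geq 1$. Taking $u:=\lceil h/s\rceil\ll Mh/n$ yields $|A^h|\leq M^{2u+2}|A^n|$, which is a bound of the required form.
\end{proof}

\section{The necessity of long plateaus}

Here we prove Theorem~\ref{thm:sharp}, Proposition~\ref{prop:nonsymmetric}, and Theorem~\ref{thm:gromov}. All of our examples come from a single device, which converts partial injections of a finite set into subsets of a matrix group.

\subsection{From partial injections to groups}

A \emph{partial injection} of a finite set $V$ is a bijection $f$ between two subsets of $V$, and its \emph{rank} is $\rk f:=|\dom f|$. Maps act on the right, so that $fg$ means $f$ followed by $g$, wherever this is defined.

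The next lemma adapts Olshanski's observation~\cite{olshanski} that double cosets of a pointwise stabilizer generically multiply like partial injections. Its use of ranks is also related to the use of inverted orbits by Bartholdi and Erschler~\cite{BE}. The group $\Gamma$ will be trivial except in Section~\ref{sec:lamplighter}.

\begin{lemma}\label{lem:transfer}
Let $V$ be a finite nonempty set, let $d:=3|V|$, and let $\Gamma$ be a group. Let $\mathcal{F}$ be a finite set of pairs $(f,\gamma)$, where $f$ is a partial injection of $V$ and $\gamma\in\Gamma$, and suppose that $(\id,1)\in\mathcal{F}$. Let $\mu_h$ be the least value of $\rk f$ over $(f,\gamma)\in\mathcal{F}^h$, and let $N_h$ be the number of pairs attaining it. Then there are finite sets $1\in A_p\subseteq\GL_d(\mathbb{F}_p)\times\Gamma$, indexed by the primes, such that for each fixed $h\geq 1$ we have
$$|A_p^h|=(N_h+o(1))\,p^{d(d-\mu_h)}\quad\text{as $p\to\infty$.}$$
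If $\mathcal{F}$ is closed under inversion, then the sets $A_p$ are symmetric.
\end{lemma}

\begin{proof}
Index the standard basis vectors $e_v$ of $\mathbb{F}_p^d$ by three disjoint copies $V,V',V''$ of $V$. Let $E$ be the span of $\{e_v:v\in V\}$, and define
$$U_f:=\{x\in\GL_d(\mathbb{F}_p): e_vx=e_{vf}\text{ for all }v\in\dom f\},\qquad A_p:=\bigcup_{(f,\gamma)\in\mathcal{F}}U_f\times\{\gamma\}.$$
Clearly $U_f^{-1}=U_{f^{-1}}$ and $U_fU_g\subseteq U_{fg}$.

Let $U_f^*$ consist of those $x\in U_f$ for which the vectors $e_vx$, for $v\in V\setminus\dom f$, are linearly independent modulo $E$. The sets $U_f^*$ are pairwise disjoint. Membership in $U_f$ prescribes $\rk f$ rows of a matrix, and a random choice of the other rows gives an element of $U_f^*$ with probability $1-o(1)$. So $U_f$ and $U_f^*$ both have size $(1+o(1))p^{d(d-\rk f)}$. It now suffices to show that
\begin{equation}\label{eq:double-coset}
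U_f^*U_g\supseteq U_{fg}^*,
\end{equation}
since then $A_p^h$ contains $\bigcup U_f^*\times\{\gamma\}$ and is contained in $\bigcup U_f\times\{\gamma\}$, where both unions run over $(f,\gamma)\in\mathcal{F}^h$.

The subgroup $S:=U_{\id}$ acts transitively on tuples of a given length that are linearly independent modulo $E$, and the coset $Sx$ is determined by $(e_vx)_{v\in V}$. Hence each $U_f^*$ is a single double coset of $S$. Since $U_f^*U_g$ is a union of double cosets, we only need to show that it meets $U_{fg}^*$. Let $x$ be a permutation of the basis that extends $f$ and sends the rest of $V$ into $V'$. Let $y$ be one that extends $g$, sends the rest of $V$ into $V''$, and fixes $V'$ pointwise. Then $x\in U_f^*$, $y\in U_g$, and $xy\in U_{fg}^*$. This proves \eqref{eq:double-coset}.
\end{proof}

The following language is convenient. Given a finite alphabet, an \emph{automaton} is a finite set $V$ together with a partial injection for each letter $g$. We draw it as a directed graph with an edge labeled $g$ from $v$ to $vg$. Every word $w$ in the letters and their inverses defines a partial injection of $V$, whose rank we denote by $\rk w$. Unless we say otherwise, $\mathcal{F}$ consists of the identity, the letters, and their inverses. Thus $\mu_h$ is the least rank of a word of length at most $h$.

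The \emph{tree} $T(w)$ of a word $w$, introduced by Munn~\cite{munn}, is the subtree of the Cayley graph of the free group that $w$ traces out. It is itself an automaton, and its number of edges is at most the length of $w$. A \emph{morphism} of automata is a map of vertices that preserves labeled directed edges. The word $w$ is defined at $v\in V$ exactly when some morphism $T(w)\to V$ sends the starting vertex to $v$. Moreover, such a morphism is determined by its value at any one vertex. Therefore
$$\rk w=\#\{\text{morphisms }T(w)\to V\}.$$

\subsection{A single plateau}

The idea is to force every short word of low rank to spell out a fixed long word. We do this by including the trees of all the other short words in our automaton.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix positive integers $j,R,\ell$, and put $c:=\lceil j/2\rceil$. We use two letters $g,\pi$. Let
$$V_0:=[-(c-1),c-1]\cup\{q_1,\ldots,q_R\}.$$
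The letter $g$ fixes each $q_u$, sends $x$ to $x+1$ for $x<c-1$, and is undefined at $c-1$. The letter $\pi$ acts as the cycle $q_R\to\cdots\to q_1\to 0\to q_R$ and fixes the other points. Let $V_1$ consist of $R+1$ disjoint copies of $T(w)$ for each word $w$ of length at most $\ell$ whose tree has no $g$-path with $j$ edges. We work with $V:=V_0\sqcup V_1$. Since $2c-2<j$, the word $g^j$ is defined only at $q_1,\ldots,q_R$.

We claim that
\begin{equation}\label{eq:rank-bound}
\mu_i\geq R-\max\{0,i-j-c\}\quad\text{for all $i\leq\ell$.}
\end{equation}
Let $w$ have length at most $i$. If $T(w)$ has no $g$-path with $j$ edges, then $\rk w\geq R+1$. Otherwise let $\sigma$ be such a path. For each $u$, map all of $\sigma$ to $q_u$ and try to extend this outward to a morphism $T(w)\to V_0$. The only points of $V_0$ where a letter or its inverse is undefined are $\pm(c-1)$, and they are at distance at least $c$ from $q_u$. So the extension can fail only at an edge whose nearer endpoint is at distance at least $c$ from $\sigma$. There are at most $\max\{0,i-j-c\}$ such edges. At most one value of $u$ fails at each of them, because the letters act injectively and each of $g^{\pm1}$ is undefined at only one point of $V_0$. This proves \eqref{eq:rank-bound}.

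For (1), let $j$ be least with $\lceil 3j/2\rceil\geq m$. Then
$$j\leq n\leq m\leq j+c\leq m+1\quad\text{and}\quad |r|+1\leq 2(n-j+1).$$
Take $R:=1$ and $\ell:=m$. By \eqref{eq:rank-bound} we have $\mu_n=\mu_m=1$. The word $g^j\pi g^c$ has rank $0$, so $\mu_{m+2}=0$. Every word has even rank on $V_1$, so a word of rank $1$ maps one point of $V_0$ to a point of $V_0$. Hence $N_m\leq 4c^2$. For $a,b\geq 0$ with $a+b\leq n-j-2$, the word $g^a\pi g^j\pi g^b$ has rank $1$ and sends $-a$ to $b$. Counting $g^j$ as well, we get
$$N_n\geq 1+\binom{n-j}{2}\gg(|r|+1)^2.$$
Lemma~\ref{lem:transfer} now gives (1).

For (2), take $j:=n$, $R:=h$, and $\ell:=m$. By \eqref{eq:rank-bound} we have $\mu_n=R$ and $\mu_m\geq R-r$. Put $i:=\lfloor(h-n)/2\rfloor$. The word $g^n(\pi g)^i$ is undefined at $q_u$ for all $u\leq i-c+1$, so
$$R-\mu_h\geq i-c+1\geq(h-2n)/2\geq h/6.$$
Lemma~\ref{lem:transfer} gives (2), with $K=p^{dr+o(1)}$.
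\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonsymmetric}]
The first assertion is standard. With $B:=A^n$, two applications of Ruzsa's triangle inequality $|X||YZ|\leq|YX||X^{-1}Z|$ give
$$|B||A^{h+1}|\leq|A^h||B^{-1}A^{n+1}|\quad\text{and}\quad|B||B^{-1}A^{n+1}|\leq|A^{2n}||A^{2n+1}|\leq K^2|B|^2.$$

For the second assertion, let $V_0:=[1,n]\cup\{q\}$. The letter $g$ fixes $q$, sends $x$ to $x+1$ for $x<n$, and is undefined at $n$. The letter $\pi$ is the cycle $q\to1\to\cdots\to n\to q$. Adjoin two copies of $T(w)$ for each positive word $w$ of length at most $2n$ that has no factor $g^n$, and let $\mathcal{F}:=\{\id,g,\pi\}$.

Each of these words $w$ has rank at least $2$. Every other positive word of length at most $2n$ has the form $ug^nv$, where $u,v$ have length at most $n$. It has rank exactly $1$, since $g^n$ is defined only at $q$ and both $u^{-1}$ and $v$ are defined at $q$. Thus $\mu_n=\mu_{2n}=1$ and $N_{2n}\leq(n+1)^2$. Finally, $g^n\pi g^n$ has rank $0$, and we apply Lemma~\ref{lem:transfer}.
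\end{proof}

\subsection{Groups of exponential growth}\label{sec:lamplighter}

\begin{proof}[Proof of Theorem~\ref{thm:gromov}]
The first assertion follows from Theorem~\ref{thm:endpoint} with $h=2n$ and the result of Breuillard, Green, and Tao quoted in the introduction.

For the second, fix an integer $a\geq2$ with $\theta(4a+2)\leq 5a$. For any $b\in\mathbb{N}$, put $k:=ab$ and $n:=4k+2b$, so that $\lceil\theta n\rceil\leq 5k$. Let $\Gamma:=(\mathbb{Z}/2\mathbb{Z})\wr\mathbb{Z}$ be the lamplighter group, with the lamps placed on the edges of $\mathbb{Z}$. Let $t$ be the step to the right. Let $S$ consist of the identity and the four elements that take one step and may toggle the lamp on the edge crossed. Let $W$ be the subgroup of configurations with the lamplighter at $0$ and all lit lamps between $-k$ and $k$. Then $W\subseteq S^{4k}$ and $WS^k=\bigcup_{|i|\leq k}Wt^i$, so
$$S^kWS^k=\bigcup_{|i|,|i'|\leq k}t^iWt^{i'}.$$

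Take one letter for each element of $S$. Call a positive word of length $4k$ a \emph{key} if its value in $\Gamma$ lies in $W$. Let $V$ be the disjoint union of the trees $T(w)$, over all words $w$ of length at most $5k$ such that no path in $T(w)$ spells a key. Let $\mathcal{F}$ consist of $(\id,1)$, the letters paired with their values in $\Gamma$, and the inverses of these pairs.

Keys are reduced words, so a word $w$ of length at most $5k$ has rank $0$ if and only if some path in $T(w)$ spells a key. In that case $w$ visits both ends of the path. The part of $w$ between two such visits has length at least $4k$ and has value in $W$, so the value of $w$ lies in $S^kWS^k$. Hence $\mu_n=\mu_{5k}=0$ and $N_{5k}\leq(2k+1)^2|W|$.

On the other hand, $N_n$ counts every element $t^ixt^{i'}$ with $x\in W$ and $|i|,|i'|\leq b$. These elements are distinct if we require both outermost lamps of $x$ to be lit, so $N_n\geq(2b+1)^2|W|/4$. By Lemma~\ref{lem:transfer}, we have $|A_p^{5k}|\leq 5a^2|A_p^n|$ for large $p$. The group $\langle A_p\rangle$ maps onto $\Gamma$ and therefore has exponential growth.
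\end{proof}

\section{Many plateaus}

It remains to prove Theorem~\ref{thm:patterns} and Corollary~\ref{cor:implications}. The main task is to make the least rank drop at exactly the prescribed lengths.

\begin{proposition}\label{prop:drops}
Let $1=j_1<\cdots<j_t$ satisfy $j_{l+1}\leq\lceil 3j_l/2\rceil+1$ for all $l<t$. Then there is an automaton such that $\mu_h<\mu_{h-1}$ if and only if $h\in\{j_1,\ldots,j_t\}$.
\end{proposition}

We use letters $g_1,\ldots,g_t$, and we aim to make $g_i^{j_i}$ a word of least rank throughout the $i$-th plateau. As before, we penalize its competitors by including their trees in the automaton. These trees must now be enlarged so that they do not disturb the earlier plateaus.

\subsection{Graded automata}

Put $c_l:=\lceil j_l/2\rceil$. Let $k_l:=c_l$ if $l<t$ and $j_{l+1}\geq j_l+2$, and let $k_l:=0$ otherwise. Then $k_l\leq c_l$, and $k_l<c_i$ whenever $l<i$.

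In any automaton, the components of the graph of $g_l$-edges are directed cycles and directed paths, possibly with no edges. A \emph{graded automaton} is an automaton with a nonnegative integer \emph{height} at each vertex, such that the following hold for all $l$:
\begin{enumerate}
\item[(G1)] Adjacent vertices have heights differing by at most $1$, and $g_l^{\pm1}$ are defined at every vertex of positive height.
\item[(G2)] Every $g_l$-component that is a path has fewer than $j_l$ edges.
\item[(G3)] On every $g_l$-cycle, the height is constant and at least $k_l$.
\end{enumerate}
By (G2), the word $g_l^{j_l}$ is defined precisely on the $g_l$-cycles. Also, \emph{every vertex of height at least $c_l$ lies on a $g_l$-cycle}, since otherwise (G1) would place it in a path component with at least $2c_l\geq j_l$ edges. We say that a graded automaton has \emph{class $i$} if it has no $g_l$-cycles for any $l\geq i$.

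We write $\|T\|$ for the number of edges of a graph $T$.

\begin{lemma}\label{lem:dichotomy}
Let $1\leq i\leq t$. Suppose that $T$ is the tree of a word and that $T$ has no morphism to any graded automaton of class $i$. Then:
\begin{enumerate}
\item We have $\|T\|\geq j_i$.
\item If $i<t$ and $\|T\|<j_{i+1}$, then $T$ has a vertex $v_0$ with the following property. For every graded automaton $V$ and every $x\in V$ of height at least $c_i$, some morphism $T\to V$ sends $v_0$ to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We try to complete $T$ to a graded automaton, by a closure process similar to Stephen's procedure for inverse monoids~\cite{stephen}. A \emph{segment of level $l$} is a maximal $g_l$-path in $T$ with at least one edge. For such a segment $\tau$, write $j(\tau),c(\tau),k(\tau)$ for $j_l,c_l,k_l$.

We \emph{freeze} segments one at a time, starting with none frozen. At any stage, let $\delta(u,v)$ be the number of unfrozen edges on the path between $u$ and $v$. The $\delta$-distance between sets is the least $\delta$-distance between their elements. Define
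$$\eta(v):=\max\bigl(\{0\}\cup\{k(\tau)-\delta(v,\tau):\tau\text{ frozen}\}\bigr).$$
If some unfrozen segment $\tau$, with endpoints $a$ and $b$, satisfies
\begin{equation}\label{eq:trigger}
\|\tau\|+\eta(a)+\eta(b)\geq j(\tau),
\end{equation}
then we freeze one such segment and repeat. Otherwise we stop. Note that $\delta$-distances never increase.

\smallskip
\emph{Step 1: Some segment of level at least $i$ gets frozen.} Suppose not. Then the final function $\eta$ is everywhere less than $c_i$. It changes by at most $1$ along each edge, and on each frozen segment $\tau$ it is constant and at least $k(\tau)$. We use $\eta$ as the height.

Close each frozen segment into a cycle by adding one edge. Prolong each unfrozen segment at both ends, through new vertices whose heights decrease by $1$ at each step, until both ends have height $0$. The resulting paths satisfy (G2) because \eqref{eq:trigger} fails.

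Now consider any vertex $v$, old or new, of height $y>0$ that has no $g_l$-edge. If $y\geq c_l$, which forces $l<i$, then add a $g_l$-loop at $v$. If $y<c_l$, then make $v$ the midpoint of a new $g_l$-path with heights $0,1,\ldots,y,\ldots,1,0$, which has $2y<j_l$ edges. The new vertices are lower than $v$, so this process terminates if we treat the heights in decreasing order. The result is a graded automaton of class $i$ containing $T$, contrary to hypothesis.

\smallskip
\emph{Step 2: An invariant.} Once some segment is frozen, let the \emph{leader} $\sigma$ be the earliest among the frozen segments of highest level. Let the \emph{surplus} $s$ be the number of frozen edges minus $j(\sigma)$. We claim that at every such stage,
\begin{equation}\label{eq:invariant}
s\geq0\quad\text{and}\quad c(\tau')\leq\max\{c(\sigma)-\delta(\sigma,\tau'),\,s\}\quad\text{for all frozen $\tau'$.}
\end{equation}
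This holds after the first freezing, by \eqref{eq:trigger}. Suppose that it has held so far, and put $c:=c(\sigma)$. Frozen segments have $\delta$-diameter $0$, so \eqref{eq:invariant} and the triangle inequality give
\begin{equation}\label{eq:height}
\eta(v)\leq\max\{c-\delta(\sigma,v),\,s\}
\end{equation}
for all $v$. Also $\eta(v)\leq c$.

Let $\tau$ be the next segment to be frozen, with endpoints $a,b$, and let $s'$ be the surplus afterward. The symbols $\delta,\eta,s$ refer to the moment before this freezing. Suppose that the vertex of $\tau$ nearest to $\sigma$ is $\alpha$ edges from $a$ and $\beta$ edges from $b$, and put $z:=c-\delta(\sigma,\tau)$. Then \eqref{eq:trigger} and \eqref{eq:height} give
\begin{equation}\label{eq:ends}
\begin{gathered}
j(\tau)\leq(\eta(a)+\alpha)+(\eta(b)+\beta),\\
\eta(a)\leq\max\{z-\alpha,s\},\qquad\eta(b)\leq\max\{z-\beta,s\}.
\end{gathered}
\end{equation}

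If the leader does not change, then $s'=s+\alpha+\beta$. Hence $j(\tau)\leq2\max\{z,s'\}$ by \eqref{eq:ends}, so $c(\tau)\leq\max\{z,s'\}$ and \eqref{eq:invariant} persists.

Now suppose that $\tau$ becomes the leader. Then $c(\tau)\geq c$, and \eqref{eq:trigger} gives
\begin{equation}\label{eq:surplus}
s'=s+j(\sigma)+\|\tau\|-j(\tau)\geq s+j(\sigma)-\eta(a)-\eta(b).
\end{equation}
The invariant persists if $s'\geq c$. It also persists if $s'\geq s$ and $\delta(\sigma,\tau)=0$. We distinguish two cases.

Suppose first that $\eta(a)+\eta(b)\leq j(\sigma)$. Then $s'\geq s$, so we may assume that $s<c$ and $z<c$. In particular $\eta(a),\eta(b)\leq c-1$. Since $j(\tau)>j(\sigma)\geq2c-1>2z$, the inequalities \eqref{eq:ends} force one of $\eta(a),\eta(b)$ to be at most $s$. Now \eqref{eq:surplus} gives $s'\geq j(\sigma)-(c-1)\geq c$.

Suppose instead that $\eta(a)+\eta(b)>j(\sigma)$. Then $j(\sigma)=2c-1$ and $\eta(a)=\eta(b)=c$, and $s'\geq s-1$. Since $\delta(a,b)>0$, the bound \eqref{eq:height} forces $s\geq c$. We may therefore assume that $s=c$, and we have $s'\geq c-1\geq 0$. A segment $\tau'$ of lower level than $\sigma$ has $c(\tau')\leq c-1\leq s'$, as required.

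Call the previously frozen segments of the same level as $\sigma$ the \emph{top} segments. Because $\eta(a)=\eta(b)=c$, each of $a,b$ is at $\delta$-distance $0$ from a top segment. So there are at least two top segments, and the most recently frozen segment $\tau_0$ is not $\sigma$. Just before $\tau_0$ was frozen, the leader was $\sigma$ and the surplus was less than $c$. Applying \eqref{eq:invariant} at that stage, we see that every top segment other than $\tau_0$ is at $\delta$-distance $0$ from $\sigma$. Thus the top segments lie in at most two classes of the relation $\delta=0$, and these must be the classes of $a$ and $b$. Every top segment $\tau'$ therefore has $\delta(\tau,\tau')=0$ and $c(\tau')=c\leq c(\tau)$. This completes the proof of \eqref{eq:invariant}.

\smallskip
\emph{Step 3: Conclusion.} Consider the final stage. By Step 1, the leader $\sigma$ has level at least $i$. Since $s\geq0$, we have $\|T\|\geq j(\sigma)\geq j_i$, which is (1).

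In the situation of (2), it follows that $\sigma$ has level exactly $i$. The number of unfrozen edges is then at most $j_{i+1}-1-j_i-s\leq c_i-s$. So $c_i-\delta(\sigma,v)\geq s\geq0$ for all vertices $v$, and \eqref{eq:invariant} becomes
$$c(\tau')\leq c_i-\delta(\sigma,\tau')\quad\text{for all frozen $\tau'$.}$$
Choose any $v_0\in\sigma$, and send it to $x$. We extend this outward one edge at a time, in such a way that the image of each vertex $v$ has height at least $c_i-\delta(\sigma,v)$. If the next edge $vv'$ is unfrozen, then $c_i-\delta(\sigma,v)=c_i-\delta(\sigma,v')+1\geq1$, and (G1) provides the extension. If it is frozen and has label $g_l$, then the image of $v$ has height at least $c_l$. This image lies on a $g_l$-cycle, so by (G3) we can extend with no loss of height.
\end{proof}

\subsection{Assembling the examples}

\begin{proof}[Proof of Proposition~\ref{prop:drops}]
Fix $i$. For each word of length less than $j_t$ whose tree has a morphism to a graded automaton of class $i$, choose one such automaton, and let $V_i$ be the disjoint union of the chosen automata. Pick positive integers $b_t,\ldots,b_1$ with $b_i>\sum_{l>i}b_l|V_l|$ for all $i$. Let $V$ be the graded automaton consisting of $b_i$ disjoint copies of $V_i$ for each $i$.

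The word $w_i:=g_i^{j_i}$ is nowhere defined on $V_1,\ldots,V_i$, so $\rk w_i<b_i$. By Lemma~\ref{lem:dichotomy}(1), every word of length less than $j_i$ has rank at least $b_i$. Thus $\mu_{j_i}<\mu_{j_i-1}$. Also $\mu_{j_t}=0$, so there is no drop after $j_t$.

Finally, suppose that $j_i<h<j_{i+1}$, so that $k_i=c_i$. Let $w$ be a word of length at most $h$. If $T(w)$ has a morphism to a graded automaton of class $i$, then $\rk w\geq b_i>\rk w_i$. If not, then Lemma~\ref{lem:dichotomy}(2) shows that $\rk w$ is at least the number of vertices of height at least $c_i$. By (G3), this number is at least $\rk w_i$. Hence $\mu_h\geq\rk w_i\geq\mu_{j_i}$, and there is no drop at $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
Let $A$ be symmetric, and put $x_h:=\log(2\rho_h(A))\geq1$. There is a constant $D=D(H)\geq1$ such that
$$x_h\leq D\max_{i\in I_n}x_i\quad\text{whenever $\max I_n<h\leq H$.}$$
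For $n=0$, this follows from $\rho_h(A)\leq|A|$. For $n\geq1$, it follows from Theorem~\ref{thm:main} with $r=1$ and $K=\prod_{i\in I_n}\rho_i(A)$. Thus the sequence $\lambda_h:=D^{H-h}x_h$ is admissible and satisfies \eqref{eq:pattern}.

Conversely, let $\lambda_1,\ldots,\lambda_H$ be admissible. For $1\leq i\leq H$, put
$$J_i:=\{h\in[1,H]:\lambda_h\geq\lambda_i\}.$$
By admissibility, $J_i$ meets $I_n$ for every $0\leq n<\max J_i$. So its elements satisfy the hypothesis of Proposition~\ref{prop:drops}. Apply Lemma~\ref{lem:transfer} to the resulting automaton, with a prime $p$ that is large in terms of $H$ and satisfies $\log p\asymp_H\lambda_i$. There are only finitely many possible sets $J_i$, so the estimates are uniform. We obtain a symmetric subset $A_i$ of a finite group such that
$$\log\rho_h(A_i)\asymp_H\lambda_i\ \text{ for }h\in J_i,\qquad 0\leq\log\rho_h(A_i)\ll_H1\ \text{ for }h\in[1,H]\setminus J_i.$$
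(For $h=1$, this uses $d>\mu_1$.) Let $A:=A_1\times\cdots\times A_H$. Then $\log\rho_h(A)=\sum_i\log\rho_h(A_i)$. Every term of this sum is $\ll_H\lambda_h$, and the term $i=h$ is $\gg_H\lambda_h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:implications}]
If $I_n\subseteq I$ for some $n<h$, then $h>\max I_n$. The polynomial bound comes from Theorem~\ref{thm:main}, or from $\rho_h(A)\leq\rho_1(A)$ if $n=0$. Otherwise $[1,h]\setminus I$ meets $I_n$ for all $n<h$. Proposition~\ref{prop:drops} and Lemma~\ref{lem:transfer} then give symmetric sets for which $\rho_h$ tends to infinity while $\rho_i$ stays bounded for all $i\in I$.
\end{proof}

\section{Further questions}

Theorem~\ref{thm:gromov} leaves a gap. For which $\theta$ does a bound $|A^{\lceil\theta n\rceil}|\leq K|A^n|$ at one large radius force $\langle A\rangle$ to be virtually nilpotent? The critical value lies between $5/4$ and $3/2$. The examples in Theorem~\ref{thm:sharp} do not settle the matter, because they live in finite groups.

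We have made no attempt to optimize the constant in Theorem~\ref{thm:main}. The first new case asks for the least $C$ such that $|A^4|\leq K|A^2|$ implies $|A^5|\leq K^C|A^2|$ for symmetric $A$. We also do not know whether the bound in Theorem~\ref{thm:endpoint} can be made polynomial in $K$.

Finally, for sets that need not be symmetric, Proposition~\ref{prop:nonsymmetric} determines only when a single plateau is permanent. It would be interesting to find the analogue of Theorem~\ref{thm:patterns} for such sets.

\end{document}
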